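\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{condition}[theorem]{Condition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A Widder theorem for the Stefan problem]{A Widder theorem for ancient
solutions of the one-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35R35; Secondary 35B08, 35C07, 60G40, 80A22}

\begin{abstract}
We classify the ancient solutions of the one-phase Stefan problem in $\R^n$
up to a term of quadratic growth, assuming no bound on the solutions
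themselves. Each solution has a trace, which is a measure on
$\R^n\setminus\{0\}$, and we characterize the measures that occur. The trace
determines the solution if the ice contains the ball of radius $\sqrt{2n|t|}$
at all early times, and this constant is optimal. For traveling waves the
corresponding threshold is an Ivantsov paraboloid.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with ancient solutions of the parabolic obstacle problem
\begin{equation}\label{eq:main}
 w_t-\Delta w=-\chi_{\{w>0\}},\qquad w\geq0
 \qquad\mbox{in } Q:=\R^n\times(-\infty,T),
\end{equation}
where $n\geq1$ and $0<T\leq\infty$. A solution is a continuous function
satisfying \eqref{eq:main} in the sense of distributions. Nothing is assumed
about its growth. We call $w$ a \emph{melting} solution if it is nondecreasing
in $t$. In that case $\theta=w_t$ satisfies
\begin{equation}\label{eq:stefan}
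 (\theta+\chi_{\{w>0\}})_t=\Delta\theta ,
\end{equation}
the weak form of the one-phase Stefan problem with temperature $\theta$ and
ice $\{w=0\}$.

By a theorem of Widder \cite{W63} (see \cite{LZ} for $n\geq2$), the
nonnegative ancient solutions of the heat equation are exactly the
superpositions
\[
 h_\nu:=\int e_\xi\,d\nu(\xi),\qquad
 e_\xi(x,t):=\exp(\xi\cdot x+|\xi|^2t).
\]
Our purpose is to find the counterpart of this theorem for \eqref{eq:main}.

Write $\R^n_*:=\R^n\setminus\{0\}$ and $\rho(x,t):=(1+|x|^2+|t|)^{1/2}$. For a
nonnegative Borel measure $\nu$ on $\R^n_*$ and $r>0$, let $\nu_r$ be the
restriction of $\nu$ to $\{|\xi|>r\}$, and set
\[
 N_\nu(r):=r^2\,\nu(\{|\xi|>r\}).
\]
Let $\cM$ be the set of $\nu$ such that $h_{\nu_r}<\infty$ in $Q$ for every
$r>0$, and let $\cM_0$ be the set of finite measures in $\cM$.

For $z=(x,t)\in Q$ and $\xi\in\R^n$, let $\Prob^\xi_z$ be the law of the path
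\[
 Z_s=(X_s,t-s),\qquad X_s=x+2s\xi+\sqrt2\,B_s,\qquad s\geq0,
\]
where $B$ is a standard Brownian motion. Expectation under $\Prob^0_z$ is
denoted by $\E_z$. For an open set $D\subset Q$, put
$\tau_D:=\inf\{s\geq0; Z_s\notin D\}$. We define
\begin{equation}\label{eq:W}
 W_\nu(z):=\sup_D\left\{\int e_\xi(z)\,\Prob^\xi_z(\tau_D=\infty)\,d\nu(\xi)
 -\E_z\tau_D\right\}\in[0,\infty],
\end{equation}
the supremum being taken over open sets with $\E_z\tau_D<\infty$.

The first result classifies all ancient solutions modulo $O(\rho^2)$.

\begin{theorem}\label{th:trace}
The following statements hold.
\begin{itemize}
\item[{\rm(i)}]
For every solution $w$ of \eqref{eq:main} there is exactly one $\nu\in\cM$,
called the trace of $w$, such that for some constant $C$,
\begin{equation}\label{eq:rep}
 \left|w(z)-\int_{|\xi|>1/\rho(z)}e_\xi(z)\,d\nu(\xi)\right|
 \leq C\rho^2(z),\qquad z\in Q.
\end{equation}
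Thus two solutions have the same trace if and only if their difference is
$O(\rho^2)$.
\item[{\rm(ii)}]
A measure $\nu\in\cM$ is the trace of a solution if and only if
$W_\nu(0,0)<\infty$. In this case $W_\nu$ is the smallest solution with trace
$\nu$, and it is a melting solution.
\item[{\rm(iii)}]
There are constants $0<c_n\leq C_n$ such that, for $\nu\in\cM$ to be a trace,
the inequality $\limsup_{r\to0}N_\nu(r)\leq C_n$ is necessary and the
inequality $\limsup_{r\to0}N_\nu(r)<c_n$ is sufficient.
\end{itemize}
\end{theorem}

The quadratic ambiguity disappears when there is enough ice in the distant
past. The following condition describes solutions that emerge from the
completely frozen state.

\begin{condition}\label{con:ice}
For every $K>0$ there is $t_K<0$ such that $w(x,t)=0$ whenever $t\leq t_K$ and
$|x|\leq K\sqrt{|t|}$.
\end{condition}

\begin{theorem}\label{th:unique}
The following statements hold.
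\begin{itemize}
\item[{\rm(i)}]
If a solution $w$ with trace $\nu$ vanishes on
$\{|x|\leq\sqrt{2n|t|},\ t\leq t_0\}$ for some $t_0<0$, then $w=W_\nu$.
\item[{\rm(ii)}]
If $T<\infty$ and $0<a<\sqrt{2n}$, then there are two distinct melting
solutions with the same trace that both vanish on
$\{|x|\leq a\sqrt{|t|},\ t\leq0\}$.
\item[{\rm(iii)}]
The map $\nu\mapsto W_\nu$ is a bijection from
$\{\nu\in\cM;\ N_\nu(r)\to0\mbox{ as }r\to0\}$ onto the set of solutions
satisfying Condition \ref{con:ice}.
\end{itemize}
\end{theorem}

For finite traces no assumption on the ice is needed.

\begin{theorem}\label{th:finite}
Let $U$ be a time-independent solution of \eqref{eq:main} and let
$\lambda\in\cM_0$. Then there is exactly one solution $w$ with trace $\lambda$
such that $U\leq w\leq U+h_\lambda$. The map $(U,\lambda)\mapsto w$ is a
bijection onto the set of melting solutions with finite trace.
\end{theorem}

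The functions $U$ are known. By the theorem of Eberle, Figalli and Weiss
\cite{EFW}, either $U$ is zero or a quadratic polynomial, or $\{U=0\}$ is a
half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a
paraboloid.

Next let $n\geq2$, $T=\infty$ and $\omega=(0,\dots,0,1)$. A \emph{traveling
wave} is a solution of the form $w=V(x+t\omega)$; other nonzero velocities
reduce to this one by rotation and scaling. With $y=(y',y_n)$, set
\[
 \Sigma:=\{\xi\in\R^n_*;\ |\xi|^2=\xi_n\},\qquad
 \Pi_p:=\{y\in\R^n;\ |y'|^2+2py_n\leq0\}.
\]
We say that the wave is \emph{$p$-frozen} if $V=0$ on $\Pi_p-b\omega$ for some
$b\in\R$.

\begin{theorem}\label{th:waves}
The following statements hold.
\begin{itemize}
\item[{\rm(i)}]
The traces of traveling waves are exactly the measures $\nu\in\cM$ that are
concentrated on $\Sigma$ and satisfy $W_\nu(0,0)<\infty$.
\item[{\rm(ii)}]
An $(n-1)$-frozen wave with trace $\nu$ equals $W_\nu$. For each $0<p<n-1$
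there are two distinct $p$-frozen melting waves with the same trace.
\item[{\rm(iii)}]
The map $\nu\mapsto W_\nu$ is a bijection from the measures on $\Sigma$ with
$N_\nu(r)\to0$ onto the waves that are $p$-frozen for every $p>0$.
\end{itemize}
\end{theorem}

Part (iii) covers every wave whose ice is the subgraph of a function of $y'$
of subquadratic growth, and so all Lipschitz fronts. We also find that the
rigidity of stationary ice has no analogue for melting ice.

\begin{corollary}\label{cor:shape}
Let $\mathcal K\subset\R^n$ be compact and convex, with $0$ in its interior.
There is a melting solution in $\R^{n+1}$ such that for every
$0<\varepsilon<1$ and all sufficiently negative $t$,
\[
 (1-\varepsilon)|t|\mathcal K\subset\{x;\ w(x,t)=0\}
 \subset(1+\varepsilon)|t|\mathcal K.
\]
\end{corollary}

We turn to earlier work. Ancient solutions of \eqref{eq:main} with quadratic
growth were studied by Caffarelli, Petrosyan and Shahgholian \cite{CPS}, who
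showed that they are convex in $x$ and nonincreasing in $t$. The stationary
classification was completed in \cite{EFW}, where its long history is
described. Solutions of quadratic growth are the blow-up limits in the local
theory of the Stefan problem, for which we refer to \cite{FRS} and, in the
radial case, to \cite{KW}. All of them have trace zero, and none of them melts
unless it is stationary. As far as we know, no classification was available
in a class that contains nonstationary melting solutions.

Particular melting solutions are classical. Besides planar fronts, there are
the melting versions of the spheres of Frank \cite{Fr} and of the paraboloids
of Ivantsov \cite{Iv} and Horvay and Cahn \cite{HC}. Traces at a finite
initial time were studied in \cite{AK} for the Stefan problem and in \cite{AC}
for the porous medium equation. For the Fisher--KPP equation, Hamel and
Nadirashvili \cite{HN} constructed entire solutions from measures on the set
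of planar waves. In our problem the measure may have infinite mass near
$\xi=0$, and this is where both existence and uniqueness can fail.

The link between obstacle problems and optimal stopping is standard. Mixtures
of the functions $e_\xi$ are a familiar tool in sequential analysis \cite{RS},
and the functional in \eqref{eq:W} resembles the risk in the Kiefer--Weiss
problem \cite{La}. The same exponentials are used in \cite{CF} to derive
integral equations for stopping boundaries. For $n=1$, the constant in Theorem
\ref{th:unique} is also the one that separates finite from infinite mean exit
times for square-root boundaries \cite{Sh}.

In the proofs, the Appell transformation sends $t=-\infty$ to an initial time,
as in \cite{W63}, and concentrates the nonlinear term at one point. The trace
is the initial trace away from that point; compare \cite{MV}. The main
estimate says that ordered traces give solutions which are ordered up to
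$C\rho^2$, with no logarithmic loss. An error of exactly this size is
invisible to stopping times of finite mean, and uniqueness follows. Existence
rests on a super-solution in which every frequency is switched off at its own
parabolic scale.

Section~2 presents the explicit solutions which show that our thresholds are
sharp. The trace is constructed in Section~3 and the comparison functions in
Section~4. We prove the theorems in Section~5 and comment on what remains open
in Section~6. A Liouville lemma is proved in Appendix~\ref{sec:app}.

\section{Explicit solutions}

In both families below, $\theta$ is nondecreasing in $t$, is caloric where it
is positive, and satisfies $\theta_t=|\nabla\theta|^2$ on a smooth free
boundary. It also vanishes on any given bounded set for sufficiently negative
$t$. Hence $w=\int_{-\infty}^t\theta\,dt$ satisfies $\{w>0\}=\{\theta>0\}$,
and integrating \eqref{eq:stefan} shows that $w$ is a melting solution.

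\subsection{Self-similar solutions}\label{sub:self}
Let $T<\infty$. For $a>0$, set $A(a):=\frac12a^ne^{-a^2/4}$ and
\[
 \Theta_a(r):=A(a)\int_a^{\max\{a,r\}}s^{1-n}e^{s^2/4}\,ds,\qquad
 \theta_a:=\Theta_a\left(\frac{|x|}{\sqrt{T-t}}\right).
\]
We have $\Theta_a''+(\frac{n-1}{r}-\frac r2)\Theta_a'=0$ for $r>a$ and
$\Theta_a'(a+)=a/2$. These are the heat equation and the free boundary
condition. We obtain a melting solution $w_a$ with ice
$\{|x|\leq a\sqrt{T-t}\}$.

The function $A$ increases on $(0,\sqrt{2n})$ and then decreases to $0$. So
for $a<\sqrt{2n}$ there is $b>\sqrt{2n}$ with $A(b)=A(a)$. Then
$0\leq\theta_a-\theta_b\leq\Theta_a(b)$, and this difference vanishes for
$T-t\geq|x|^2/a^2$. Therefore
\begin{equation}\label{eq:pair1}
 0\leq w_a-w_b\leq\Theta_a(b)\,a^{-2}|x|^2 .
\end{equation}

\subsection{Paraboloidal traveling waves}\label{sub:ivantsov}
Let $n\geq2$, $y=x+t\omega$ and $Y:=|y|+y_n$. This is Ivantsov's variable
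\cite{Iv}; see \cite[Appendix A]{FKTY} for the reduction in any dimension,
carried out there for nonlinear diffusion. We have
\[
 Y_t=\frac{Y}{|y|},\qquad|\nabla Y|^2=\frac{2Y}{|y|},\qquad
 \Delta Y=\frac{n-1}{|y|}.
\]
For $\theta=\Psi(Y)$ the heat equation reads $2Y\Psi''+(n-1-Y)\Psi'=0$, and
the free boundary condition reads $\Psi'=1/2$. For $p>0$ we thus take
\[
 \Psi_p(Y):=\tilde A(p)\int_p^{\max\{p,Y\}}s^{-\frac{n-1}2}e^{s/2}\,ds,\qquad
 \tilde A(p):=\tfrac12p^{\frac{n-1}2}e^{-p/2}.
\]
The resulting wave $V_p(y)$ has ice $\{Y\leq p\}=\Pi_p+\frac p2\omega$. The
function $\tilde A$ increases on $(0,n-1)$ and then decreases to $0$. For
$p<n-1$ choose $p'>n-1$ with $\tilde A(p')=\tilde A(p)$. As before,
\begin{equation}\label{eq:pair2}
 0\leq V_p(y)-V_{p'}(y)\leq\Psi_p(p')\left(y_n+\frac{|y'|^2}{2p}\right)_+
 \leq C\rho^2(x,t).
\end{equation}

\section{The trace}

Write $L:=\partial_t-\Delta$, let $G(x,t):=(4\pi t)^{-n/2}e^{-|x|^2/4t}$, and
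let $S(t)$ be convolution with $G(\cdot,t)$. This section concerns the class
\[
 \cP:=\{w\in C(Q);\ w\geq0,\ M(w):=\|Lw\|_{L^\infty(Q)}<\infty\}.
\]
Its members belong to $W^{2,1}_{p,{\rm loc}}$ for all $p<\infty$. It contains
all solutions of \eqref{eq:main}, and the caloric functions $h_\lambda$ with
$\lambda\in\cM_0$. We shall establish the following properties.

\begin{proposition}\label{pro:trace}
There is an additive map $\tr:\cP\to\cM$, depending only on the values of the
function for $t<0$, such that {\rm(i)--(iv)} hold.
\begin{itemize}
\item[{\rm(i)}]
$\tr h_\lambda=\lambda$ for $\lambda\in\cM_0$. If $\tr w=\nu$ and $z\in Q$,
then the translate $w(\cdot+z)$ has trace $e_\xi(z)\,d\nu(\xi)$.
\item[{\rm(ii)}]
If $\tr w=\nu$, then for $0<r\leq1$,
\[
 N_\nu(r)\leq r^2\nu(\{|\xi|>1\})+C(n)\big(r\,w(0,0)+M(w)\big).
\]
If $w$ satisfies Condition \ref{con:ice}, then $N_\nu(r)\to0$ as $r\to0$.
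\item[{\rm(iii)}]
If $w_j\to w$ locally uniformly and $\sup_jM(w_j)<\infty$, then
$\tr w_j\to\tr w$ vaguely on $\R^n_*$.
\item[{\rm(iv)}]
$\tr w_1\leq\tr w_2$ if and only if $w_1-w_2\leq C\rho^2$ in $Q$ for some $C$.
In this case one may take $C=C(n)\big(w_1(0,0)+M(w_1)+M(w_2)\big)$.
\end{itemize}
\end{proposition}

\subsection{The Appell transformation}
A nonnegative caloric function in a strip, continuous up to the initial time,
is the heat extension of its initial values \cite{W44,Ar}. Applying this to
$w\in\cP$, after subtracting the heat potential of $Lw$ and adding a constant,
we get
\begin{equation}\label{eq:duhamel}
 w(t)=S(t-s)w(s)+\int_s^tS(t-t')Lw(t')\,dt',\qquad s<t<T.
\end{equation}
For $\eta\in\R^n$ and $\sigma>0$, define
\[
 \hat w(\eta,\sigma):=G(\eta,\sigma)\,
 w\left(\frac\eta{2\sigma},-\frac1{4\sigma}\right),\qquad
 F(\eta,\sigma):=\frac{G(\eta,\sigma)}{4\sigma^2}.
\]
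Differentiation gives $L\hat w=(4\sigma^2)^{-1}\widehat{Lw}$. Moreover
$\hat e_\xi=G(\cdot-\xi,\cdot)$, and with $s=1/(4\sigma)$,
\begin{equation}\label{eq:change}
 \int\psi(\eta)\hat w(\eta,\sigma)\,d\eta
 =\int\psi\left(\frac y{2s}\right)G(y,s)w(y,-s)\,dy .
\end{equation}
With $M=M(w)$, these facts and \eqref{eq:duhamel} yield
\begin{equation}\label{eq:hat}
 |L\hat w|\leq MF,\qquad
 \|\hat w(\sigma)\|_{L^1}\leq w(0,0)+\frac M{4\sigma}.
\end{equation}
For each $r>0$, the function $F$ is bounded and integrable on
$\{|\eta|\geq r\}\times(0,1]$.

\begin{lemma}\label{lem:local}
Let $\Omega=\{r<|\eta|<R\}$ with $r>0$, and let $\phi>0$ be a radial Dirichlet
eigenfunction of $-\Delta$ in $\Omega$, with eigenvalue $\mu$. Let
$0<\sigma'<\sigma\leq1$. Assume that $v\geq0$ is continuous on
$\overline\Omega\times[\sigma',1]$ and that $|Lv|\leq MF$ in a neighborhood of
$\overline\Omega\times(\sigma',1)$. Then
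\begin{equation}\label{eq:mass}
 \int_\Omega v(\sigma')\phi\leq e^{\mu\sigma}
 \left(\int_\Omega v(\sigma)\phi+M\int_0^\sigma\!\!\int_\Omega F\phi\right),
\end{equation}
and for every $\psi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:cauchy}
 \left|\int\big(v(\sigma)-v(\sigma')\big)\psi\right|
 \leq C(\psi,\Omega)\Big(M+\sup_\Omega v(\cdot,1)\Big)\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Since $v\geq0$ and the outer normal derivative of $\phi$ is nonpositive,
\[
 \frac d{d\sigma}\int_\Omega v\phi\geq-\mu\int_\Omega v\phi-M\int_\Omega F\phi .
\]
This gives \eqref{eq:mass}. Next,
$\frac d{d\sigma}\int v\psi=\int v\Delta\psi+\int\psi Lv$ and
$|\Delta\psi|\leq C\phi$. Estimating $\int v\phi$ by \eqref{eq:mass} with
final time $1$, we obtain \eqref{eq:cauchy}.
\end{proof}

By \eqref{eq:cauchy}, the measures $\hat w(\eta,\sigma)\,d\eta$ converge
vaguely on $\R^n_*$ as $\sigma\to0$. We define $\tr w$ to be the limit.

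\begin{proof}[Proof of Proposition \ref{pro:trace} {\rm(i)--(iii)}]
Additivity is clear, and $\hat h_\lambda(\sigma)=S(\sigma)\lambda$ gives
$\tr h_\lambda=\lambda$. For $z=(x,t)$ and $y=2s\eta$ we have, as
$s\to\infty$,
\[
 \frac{G(y-x,s+t)}{G(y,s)}\to e_\eta(z),\qquad\frac{y-x}{2(s+t)}\to\eta,
\]
uniformly for bounded $\eta$. By \eqref{eq:change}, this proves the formula
for translates.

Let $\nu=\tr w$. To see that $\nu\in\cM$, take a smooth $\psi\geq0$ that
vanishes for $|\eta|\leq r/2$ and equals $1$ for $|\eta|\geq r$. The bounds
\eqref{eq:hat} justify the identity
\[
 \int\hat w(\sigma)\psi=\int\hat w(1)\psi
 -\int_\sigma^1\!\!\int\big(\hat w\Delta\psi+\psi L\hat w\big).
\]
The right-hand side stays bounded as $\sigma\to0$, by \eqref{eq:mass} and the
integrability of $F$. Hence $\nu(\{|\xi|>r\})<\infty$. The same argument for
$w(\cdot+z)$ gives $h_{\nu_r}(z)<\infty$.

For (ii), consider $w^k(x,t):=k^{-2}w(kx,k^2t)$ with $k=1/r$. Its transform is
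$k^{-n-2}\hat w(\eta/k,\sigma/k^2)$, and $M(w^k)=M$. Apply \eqref{eq:mass} in
$\Omega=\{1/2<|\eta|<3\}$, with $\phi\geq1$ for $1\leq|\eta|\leq2$, and let
$\sigma'\to0$. We get
\begin{equation}\label{eq:shell}
 r^2\nu(\{r\leq|\xi|\leq2r\})\leq e^{\mu\sigma}\left(
 \int_\Omega\widehat{w^k}(\sigma)\phi
 +M\int_0^\sigma\!\!\int_\Omega F\phi\right).
\end{equation}
For $\sigma=1$ the right-hand side is at most $C(n)(r^2w(0,0)+M)$. Summation
over dyadic shells gives the inequality in (ii). Under Condition
\ref{con:ice}, $\widehat{w^k}(\sigma)$ vanishes on $\Omega$ for fixed $\sigma$
and large $k$. Letting first $r\to0$ and then $\sigma\to0$, we see that the
left-hand side of \eqref{eq:shell} tends to $0$. Summing again, we get
$N_\nu(r)\to0$.

Finally, (iii) follows from \eqref{eq:cauchy}, which holds for $\hat w_j$ with
a bound independent of $j$.
\end{proof}

\subsection{The quadratic estimate}

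\begin{proof}[Proof of Proposition \ref{pro:trace} {\rm(iv)}]
The transform of $\rho^2$ tends to $0$ locally uniformly on $\R^n_*$, so the
stated bound implies $\tr w_1\leq\tr w_2$. For the converse, put
$v:=\hat w_1-\hat w_2$ and $\nu_i:=\tr w_i$. Below, $C$ stands for
$C(n)(w_1(0,0)+M(w_1)+M(w_2))$.

We first show that
\begin{equation}\label{eq:vanish}
 v_+(\cdot,\sigma)\to0\quad\mbox{ locally uniformly in $\R^n_*$ as }\sigma\to0.
\end{equation}
Let $B$ be an open ball with closure in $\R^n_*$, and let $m\geq0$ be the
restriction of $\nu_2-\nu_1$ to $B$. Extend $v+S(\sigma)m$ by zero to
$\sigma<0$. By Lemma \ref{lem:local}, the extension is locally integrable in
$B\times\R$. Its heat operator is bounded there, because the initial measures
cancel. So it is continuous in $B\times\R$, and \eqref{eq:vanish} follows from
$S(\sigma)m\geq0$.

Formula \eqref{eq:duhamel} applies to each $\hat w_i$ between positive times,
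and $S(\sigma-\tau)F(\tau)=G(\cdot,\sigma)/(4\tau^2)$. Hence, for
$0<\sigma'<\sigma\leq1$,
\begin{equation}\label{eq:step}
 v_+(\sigma)\leq S(\sigma-\sigma')v_+(\sigma')
 +\frac C{\sigma'}G(\cdot,\sigma),\qquad
 \|v_+(\sigma')\|_{L^1}\leq\frac C{\sigma'} .
\end{equation}
We claim that
\begin{equation}\label{eq:rough}
 v_+(\eta,\sigma)\leq\frac C\sigma\,G(\eta,16\sigma),\qquad0<\sigma\leq1.
\end{equation}
For $|\eta|^2\leq\sigma$ this follows from \eqref{eq:step} with
$\sigma'=\sigma/2$. For $|\eta|^2>\sigma$ and $k\geq0$, set
\[
 \sigma_k:=16^{-k}\sigma,\qquad r_k:=(1-2^{-k})\frac{|\eta|}2,\qquad
 m_k:=\max_{|\eta'-\eta|\leq r_k}v_+(\eta',\sigma_k).
\]
Use \eqref{eq:step} between $\sigma_{k+1}$ and $\sigma_k$, and split the
convolution at distance $r_{k+1}-r_k=2^{-k-2}|\eta|$. The near part is at most
$m_{k+1}$, and the far part is controlled by the $L^1$ bound. In the last term
of \eqref{eq:step} we have $|\eta'|\geq|\eta|/2$. Thus
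\[
 m_k\leq m_{k+1}+C\sigma_k^{-1-n/2}
 \exp\left(-\frac{4^k|\eta|^2}{64\sigma}\right).
\]
By \eqref{eq:vanish}, $m_k\to0$. The exponential is at most
$e^{-(4^k-1)/64}e^{-|\eta|^2/64\sigma}$, so summation over $k$ proves
\eqref{eq:rough}.

Now insert \eqref{eq:rough} into \eqref{eq:step} with
$\sigma'=\varepsilon\sigma$ and $\varepsilon:=(2+|\eta|^2/\sigma)^{-1}$. Since
\[
 G(\eta,(1+15\varepsilon)\sigma)\leq
 e^{15\varepsilon|\eta|^2/4\sigma}G(\eta,\sigma)\leq e^4G(\eta,\sigma),
\]
we obtain
\[
 v_+(\eta,\sigma)\leq\frac C{\varepsilon\sigma}G(\eta,\sigma)
 =C\left(\frac2\sigma+\frac{|\eta|^2}{\sigma^2}\right)G(\eta,\sigma).
\]
In the original variables this is $w_1-w_2\leq C(|t|+|x|^2)$ for $t\leq-1/4$.
The bound for $t>-1/4$ follows from \eqref{eq:duhamel}.
\end{proof}

\section{Comparison functions}

Here we show that a finite measure can be added to, or removed from, the trace
of any solution. We also construct a super-solution that will allow us to pass
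to infinite measures.

\begin{proposition}\label{pro:add}
Let $\nu\in\cM$ and $\lambda\in\cM_0$. The relation
\begin{equation}\label{eq:relation}
 w\leq w'\leq w+h_\lambda
\end{equation}
is a one-to-one correspondence between the solutions $w$ with $\tr w=\nu$ and
the solutions $w'$ with $\tr w'=\nu+\lambda$.
\end{proposition}

\subsection{A comparison principle}
A continuous function $\overline w\geq0$ is a super-solution if
$L\overline w\geq-1$. A continuous function $\underline w$ is a sub-solution
if $L\underline w\leq-1$ in $\{\underline w>0\}$. For such a pair,
$(\underline w-\overline w)_+$ is subcaloric, so comparison holds in bounded
cylinders.

We use three standard facts about \eqref{eq:main}; see \cite{Fri,CPS}. The
Cauchy--Dirichlet problem in a cylinder over a ball is solvable for
nonnegative continuous data. A locally bounded sequence of solutions has a
subsequence converging locally uniformly to a solution. Finally,
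\begin{equation}\label{eq:nondeg}
 w(x_0,t_0)>0\quad\mbox{ implies }\quad
 \sup_{B_R(x_0)\times(t_0-R^2,t_0]}w\geq\frac{R^2}{2n+1}.
\end{equation}
We also recall the Cameron--Martin formula: if the event $\mathcal A$ depends
on the path up to time $s$, then
\begin{equation}\label{eq:CM}
 \E_z[h_\lambda(Z_s);\mathcal A]
 =\int e_\xi(z)\,\Prob_z^\xi(\mathcal A)\,d\lambda(\xi).
\end{equation}

\begin{lemma}\label{lem:small}
If $\lambda\in\cM_0$ and $0\leq d\leq\min\{h_\lambda,C\rho^2\}$, then
$\E_zd(Z_s)\to0$ as $s\to\infty$.
\end{lemma}

\begin{proof}
For $\delta>0$ we have $\E_z[\rho^2(Z_s);|X_s|>2\delta s]\to0$. Under
$\Prob^\xi_z$ we have $X_s/(2s)\to\xi$. So \eqref{eq:CM} gives
\[
 \limsup_{s\to\infty}\E_z[h_\lambda(Z_s);|X_s|\leq2\delta s]
 \leq\int_{0<|\xi|\leq\delta}e_\xi(z)\,d\lambda(\xi).
\]
The right-hand side tends to $0$ with $\delta$, since $\lambda$ is finite.
\end{proof}

\begin{lemma}\label{lem:comp}
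Let $w_1$ be a solution and let $w_2\in\cP$ be a super-solution with
$\tr w_1\leq\tr w_2$. Then $d:=(w_1-w_2)_+$ satisfies
\begin{equation}\label{eq:subm}
 d(z)\leq\E_zd(Z_\tau)
\end{equation}
for every stopping time $\tau$ with $\E_z\tau<\infty$. If in addition
$w_1\leq w_2+h_\lambda$ for some $\lambda\in\cM_0$, then $w_1\leq w_2$.
\end{lemma}

\begin{proof}
The function $d$ is continuous and subcaloric, so $d(Z_s)$ is a local
submartingale. By Proposition \ref{pro:trace} (iv), $d\leq C\rho^2$. Doob's
inequality gives $\E_z\sup_{s\leq\tau}|X_s-x|^2\leq8n\,\E_z\tau$. Hence
$\sup_{s\leq\tau}d(Z_s)$ is integrable, and \eqref{eq:subm} follows by
dominated convergence. For the last assertion take $\tau=s\to\infty$ and use
Lemma \ref{lem:small}.
\end{proof}

\subsection{A super-solution with prescribed trace}
Fix $\zeta\in C^\infty(\R^{n+1})$ with $0\leq\zeta\leq1$, such that $\zeta=0$
for $|x|^2+|t|\leq1$ and $\zeta=1$ for $|x|^2+|t|\geq4$.

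\begin{lemma}\label{lem:super}
Let $\nu\in\cM$, $0<r_0\leq1$ and $N:=\sup_{0<r\leq r_0}N_\nu(r)<\infty$. Set
\[
 \overline w(x,t):=h_{\nu_{r_0}}(x,t)
 +\int_{|\xi|\leq r_0}\zeta(|\xi|x,|\xi|^2t)\,e_\xi(x,t)\,d\nu(\xi).
\]
Then $\overline w\in\cP$, $\tr\overline w=\nu$, and
$M(\overline w)\leq C_0N$ with $C_0=C_0(n)$. Moreover, $\overline w$ satisfies
\eqref{eq:rep}.
\end{lemma}

\begin{proof}
Put $R:=(|x|^2+|t|)^{1/2}$. The integrand vanishes unless $|\xi|R>1$, so
$\overline w$ is finite and smooth. Since $Le_\xi=0$, the heat operator of the
integrand vanishes unless $1<|\xi|R<2$. For $|\xi|R\leq2$ we have
$e_\xi\leq e^6$, and this heat operator is bounded by $C(n)|\xi|^2$. Therefore
\[
 |L\overline w|\leq C(n)R^{-2}\,\nu(\{1/R<|\xi|\leq r_0\})\leq C_0N .
\]

For $r<r_0$, let $\overline w_r$ be the function built in the same way from
$\nu_r$. It obeys the same bound and differs from $h_{\nu_r}$ by at most
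$e^6\nu(\{|\xi|>r\})$. So its trace is $\nu_r$. Since
$\overline w_r=\overline w$ for $R\leq1/r$, Proposition \ref{pro:trace} (iii)
gives $\tr\overline w=\nu$.

If $R\geq2/r_0$, the weights of $e_\xi$ in $\overline w$ and in the integral
in \eqref{eq:rep} differ only for $1/\rho<|\xi|<2/R$. The two functions thus
differ by at most $e^6N\rho^2$. If $R\leq2/r_0$, the weights differ only for
$\min\{r_0,1/\rho\}<|\xi|\leq1$, and the difference is bounded.
\end{proof}

\subsection{Adding and removing a caloric function}
We exhaust $Q$ by bounded domains and solve between barriers defined in all of
$Q$. This is a usual way of producing entire solutions; see for instance
\cite[Section 4]{FKTY}. The point to check is the trace of the limit.

\begin{proof}[Proof of Proposition \ref{pro:add}]
Fix one of $w$, $w'$. Two candidates for the other have the same trace and
differ by at most $h_\lambda$, so they coincide by Lemma \ref{lem:comp}. It
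remains to prove existence.

If $w$ is given, put $g:=w+h_\lambda$. If $w'$ is given, put
$g:=(w'-h_\lambda)_+$. Let $\nu^*$ be $\nu+\lambda$ in the first case and
$\nu$ in the second. Then $\hat g(\sigma)\to\nu^*$ vaguely on $\R^n_*$. In the
second case this holds because $g=w'-h_\lambda+(h_\lambda-w')_+$, where the
last term is $O(\rho^2)$ by Proposition \ref{pro:trace} (iv).

Take $0<T_j\uparrow T$ with $T_j<T$. Let $u_j$ solve \eqref{eq:main} in
$B_{j^2}\times(-j,T_j)$ with parabolic boundary values $g$. The function
$w+h_\lambda$ is a super-solution and $w'-h_\lambda$ is a sub-solution. Hence
\[
 w\leq u_j\leq w+h_\lambda,\qquad\mbox{respectively}\qquad
 w'-h_\lambda\leq u_j\leq w' .
\]
A subsequence converges to a solution $u$ in $Q$ with the same bounds.

Given $\psi\in C_c^\infty(\R^n_*)$, choose an annulus $\Omega$ containing its
support. For large $j$, Lemma \ref{lem:local} applies to $\hat u_j$ with
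$\sigma'=1/(4j)$, because the points involved satisfy $|x|\leq Cj<j^2$. Thus
\[
 \left|\int\hat u_j(\sigma)\psi-\int\hat g\Big(\frac1{4j}\Big)\psi\right|
 \leq C\sigma
\]
with $C$ independent of $j$. Letting $j\to\infty$ and then $\sigma\to0$, we
find $\tr u=\nu^*$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{th:trace}]
(i) Let $\nu:=\tr w$. By Proposition \ref{pro:trace} (ii), Lemma
\ref{lem:super} applies with $r_0=1$. By Proposition \ref{pro:trace} (iv),
$|w-\overline w|\leq C\rho^2$, and \eqref{eq:rep} follows. Since
\begin{equation}\label{eq:ebound}
 e_\xi(x,t)\leq e^{|x|^2/4|t|}\qquad\mbox{for }t<0,
\end{equation}
we also obtain
\begin{equation}\label{eq:parab}
 w(x,t)\leq C_K|t|\qquad\mbox{for }|x|\leq K\sqrt{|t|},\quad t\leq-1 .
\end{equation}
Suppose that \eqref{eq:rep} also holds with $\nu'\in\cM$. Evaluating at $x=0$
and using \eqref{eq:parab}, we get $\nu'(\{r<|\xi|\leq2r\})\leq Cr^{-2}$ for
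small $r$. So $N_{\nu'}$ is bounded on $(0,1]$. Lemma \ref{lem:super} provides
a member of $\cP$ with trace $\nu'$ that differs from $w$ by $O(\rho^2)$.
Hence $\nu'=\nu$.

(ii) First let $\lambda\in\cM_0$. Proposition \ref{pro:add} with $w=0$ gives a
solution $u$ with trace $\lambda$ and $0\leq u\leq h_\lambda$. We claim that
$u=W_\lambda$. By \eqref{eq:duhamel}, the process
$u(Z_s)-\int_0^s\chi_{\{u>0\}}(Z_{s'})\,ds'$ is a martingale. Thus for every
open set $D$,
\[
 u(z)\geq\E_z[u(Z_s);\tau_D>s]-\E_z\min\{\tau_D,s\},
\]
with equality for $D=\{u>0\}$. By Proposition \ref{pro:trace} (iv), Lemma
\ref{lem:small} applies to $h_\lambda-u$. Together with \eqref{eq:CM}, it
shows that
\[
 \lim_{s\to\infty}\E_z[u(Z_s);\tau_D>s]
 =\int e_\xi(z)\,\Prob^\xi_z(\tau_D=\infty)\,d\lambda(\xi).
\]
In the case of equality this also gives $\E_z\tau_D\leq h_\lambda(z)<\infty$.
The claim follows.

For $\delta>0$, the solution $u(x,t-\delta)$ has trace
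$e^{-\delta|\xi|^2}d\lambda\leq d\lambda$ and is at most $h_\lambda(x,t)$. By
Lemma \ref{lem:comp} it is at most $u(x,t)$. So $W_\lambda$ is melting.

Now let $\nu\in\cM$. By monotone convergence in \eqref{eq:W},
$W_{\nu_r}\uparrow W_\nu$ as $r\downarrow0$. Since
$W_{\nu_r}\leq h_{\nu_r}$, Lemma \ref{lem:comp} gives
\begin{equation}\label{eq:minimal}
 W_\nu\leq w\quad\mbox{ for every super-solution $w\in\cP$ with }\tr w=\nu .
\end{equation}
In particular, $W_\nu(0,0)<\infty$ if $\nu$ is the trace of a solution.

Conversely, assume that $W_\nu(0,0)<\infty$. Proposition \ref{pro:trace} (ii),
applied to $W_{\nu_r}$ with $r\to0$, shows that $N_\nu$ is bounded on $(0,1]$.
Take $\overline w$ from Lemma \ref{lem:super}. By Proposition \ref{pro:trace}
(iv), $W_{\nu_r}\leq\overline w+C\rho^2$ with $C$ independent of $r$. Hence
the convergence $W_{\nu_r}\to W_\nu$ is locally uniform, and $W_\nu$ is a
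melting solution. Its trace is $\nu$ by Proposition \ref{pro:trace} (iii), and
it is minimal by \eqref{eq:minimal}.

(iii) Necessity is contained in Proposition \ref{pro:trace} (ii). If
$\limsup_{r\to0}N_\nu(r)<c_n:=1/C_0$, we can choose $r_0$ in Lemma
\ref{lem:super} so that $M(\overline w)\leq1$. Then $\overline w$ is a
super-solution, and $W_\nu\leq\overline w<\infty$ by \eqref{eq:minimal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}]
(i) We begin with an estimate valid for any solution. By \eqref{eq:parab}, the
rescalings $w^k=k^{-2}w(kx,k^2t)$, $k\geq1$, are uniformly bounded on
$B_{K+1}\times[-2,-1]$. As $|Lw^k|\leq1$, the gradients $\nabla w^k(\cdot,-1)$
are bounded in $C^{1/2}(\overline{B_K})$. The gradient vanishes at zeros of
$w$. Consequently,
\begin{equation}\label{eq:C32}
 w(x,t)\leq C|t|^{1/4}|x-x_0|^{3/2}
\end{equation}
whenever $t\leq-1$, $|x|,|x_0|\leq K\sqrt{|t|}$ and $w(x_0,t)=0$.

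We may assume $t_0\leq-1$. Put $d:=w-W_\nu$, so that $0\leq d\leq w$, and let
$q:=|x|^2+2nt$. This polynomial is caloric. Fix $z=(x,t)$ with $t<t_0$. If
$q(z)\leq0$, then $d(z)=0$. Otherwise, for small $\delta\in(0,1)$, the point
$z$ lies in
\[
 D:=\{(x,t);\ q>\delta|t|,\ t<t_0\}.
\]
Write $\tau=\tau_D$. Since $q(Z_s)$ is a martingale,
\[
 q(z)=\E_zq(Z_{\min\{\tau,s\}})\geq\delta\,\E_z\min\{\tau,s\}.
\]
Therefore $\E_z\tau<\infty$, and $\E_zq(Z_\tau)\leq q(z)$ by Fatou's lemma.
The path runs backward in time, so it leaves $D$ at a point where
$q=\delta|t|$. Such a point is within distance $\delta\sqrt{|t|}$ of the
sphere $|x|=\sqrt{2n|t|}$, on which $w=0$. By \eqref{eq:C32} we have
$w\leq C\delta^{3/2}|t|=C\delta^{1/2}q$ there, with $C$ independent of
$\delta$. Now \eqref{eq:subm} gives
\begin{equation}\label{eq:final}
 d(z)\leq\E_zw(Z_\tau)\leq C\delta^{1/2}q(z).
\end{equation}
Letting $\delta\to0$, we get $d=0$ for $t<t_0$. By \eqref{eq:subm} with
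constant $\tau$, $d=0$ in $Q$.

(ii) The solutions $w_a$ and $w_b$ of Section \ref{sub:self} have the same
trace, by \eqref{eq:pair1}.

(iii) If $w$ satisfies Condition \ref{con:ice}, then $w=W_\nu$ by (i), and
$N_\nu(r)\to0$ by Proposition \ref{pro:trace} (ii). Conversely, let
$N_\nu(r)\to0$. Then $W_\nu$ is a solution with trace $\nu$, and
$W_\nu\leq\overline w$ as in the proof of Theorem \ref{th:trace} (iii). Fix
$K>0$ and put $R^2:=((K+1)^2+2)s$. For large $s$, \eqref{eq:ebound} shows that
on the set $\{|x|\leq(K+1)\sqrt s,\ -2s\leq t\leq-s\}$,
\[
 W_\nu\leq\overline w\leq e^{(K+1)^2/4}R^2N_\nu(1/R)=o(s).
\]
By \eqref{eq:nondeg} with radius $\sqrt s$, we have $W_\nu(x,-s)=0$ for
$|x|\leq K\sqrt s$ and large $s$. This is Condition \ref{con:ice}. The map is
injective because $\tr W_\nu=\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:finite}]
By Proposition \ref{pro:trace} (i), the trace of $U$ is unchanged on
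multiplication by $e^{-|\xi|^2}$, so it is zero. Proposition \ref{pro:add}
gives the existence and uniqueness of $w$. For $\delta>0$ we have
\[
 w(x,t-\delta)\leq U(x)+h_\lambda(x,t)\leq w(x,t)+h_\lambda(x,t),
\]
and Lemma \ref{lem:comp} shows that $w$ is melting. Since $h_\lambda\to0$ as
$t\to-\infty$, the solution $w$ determines both $U$ and $\lambda$.

Let $w$ be any melting solution with trace $\lambda\in\cM_0$. By Proposition
\ref{pro:add} there is a solution $u$ with trace zero and
$u\leq w\leq u+h_\lambda$. Then $u\leq C\rho^2$, and
\[
 u(x,t-\delta)\leq w(x,t-\delta)\leq w(x,t)\leq u(x,t)+h_\lambda(x,t).
\]
By Lemma \ref{lem:comp}, $u$ is melting. By Lemma \ref{lem:liouville} below,
it is independent of $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:waves}]
(i) Translation by $(-s\omega,s)$ multiplies the trace by
$e^{s(|\xi|^2-\xi_n)}$. So the trace of a wave is concentrated on $\Sigma$.
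Conversely, let $\nu$ be concentrated on $\Sigma$ with $W_\nu(0,0)<\infty$.
All these translates of $W_\nu$ have trace $\nu$, and hence lie above $W_\nu$.
Using both $s$ and $-s$, we see that they equal $W_\nu$.

(ii) The second assertion follows from \eqref{eq:pair2}. For the first, let
$y=x+t\omega$ and $q:=|y'|^2+2(n-1)y_n$, which is caloric in $(x,t)$. Being
the smallest solution with a given trace is a translation invariant property.
So we may assume that $V=0$ on $\{q\leq1\}$.

Let $q(z)>0$. Then $z\in D:=\{q+\delta y_n>0\}$ for small $\delta\in(0,1)$,
and $q\geq0$ on $\overline D$. The process $(q+\delta y_n)(Z_s)+\delta s$ is a
martingale, so $\E_z\tau_D<\infty$. On $\partial D$ we have $y_n\leq0$ and
$q=\delta|y_n|$. If $|y_n|\leq1$ there, then $w=0$. If $y_n<-1$, we write
$V(y)=w((y',0),y_n)$ and apply \eqref{eq:C32}, taking for $x_0$ the positive
multiple of $(y',0)$ with $|x_0|^2=2(n-1)|y_n|$. This gives
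$V(y)\leq C\delta^{3/2}|y_n|$. Thus $w\leq C\delta^{1/2}q$ on $\partial D$.
We arrive at \eqref{eq:final} again, and conclude that $w=W_\nu$.

(iii) By Theorem \ref{th:unique} (iii) and the proof of (i), it suffices to
show that a wave satisfies Condition \ref{con:ice} exactly when it is
$p$-frozen for all $p$. Condition \ref{con:ice} with $K^2=2p$, $x=(y',0)$ and
$t=y_n$ shows that $V=0$ on $\Pi_p-|t_K|\omega$. Conversely, for $p=K^2$ and
$|x|\leq K\sqrt{|t|}$ we have
\[
 |y'|^2+2py_n\leq-K^2|t|+2K^3\sqrt{|t|}\to-\infty
 \qquad\mbox{as }t\to-\infty. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shape}]
Let $H$ be the support function of $\mathcal K$. Let $\lambda$ be the image of
the surface measure on the unit sphere under
$\vartheta\mapsto H(\vartheta)\vartheta$, and put $w:=W_\lambda$. Then
$h_\lambda-C\rho^2\leq w\leq h_\lambda$, and for $t<0$,
\[
 h_\lambda(x,t)=\int_{|\vartheta|=1}
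 \exp\big(H(\vartheta)(x\cdot\vartheta-|t|H(\vartheta))\big)\,d\vartheta .
\]
On $(1-\varepsilon/2)|t|\mathcal K$ this is at most $Ce^{-c|t|}$. So
\eqref{eq:nondeg} with $R=1$ gives the first inclusion. If
$x\notin(1+\varepsilon)|t|\mathcal K$, then
$x\cdot\vartheta-|t|H(\vartheta)\geq c(|x|+|t|)$ for all $\vartheta$ in a
spherical cap of fixed radius. Hence $h_\lambda\geq ce^{c(|x|+|t|)}>C\rho^2$
for large $|t|$, and $w(x,t)>0$.
\end{proof}

\section{Discussion}

Formula \eqref{eq:rep} is reminiscent of the L\'evy--Khintchine formula. High
frequencies superpose as they do for the heat equation, while low frequencies
must be truncated and leave a remainder of second order. By Proposition
\ref{pro:add}, both the existence and the multiplicity of solutions with trace
$\nu$ depend only on the restriction of $\nu$ to an arbitrarily small
neighborhood of $\xi=0$.

We have not listed all solutions with a given trace. Theorem \ref{th:trace}
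places each of them between $W_\nu$ and $W_\nu+C\rho^2$. Theorems
\ref{th:unique}--\ref{th:waves} identify the solution when its ice is at least
of critical size, or when it is melting and has finite trace. Melting
solutions with infinite trace and less ice than this, such as $w_a$ for
$a<\sqrt{2n}$, are determined here only up to $O(\rho^2)$. The pairs in
Section~2 show that a further invariant is needed to tell them apart. We do
not know whether finitely many real parameters always suffice.

\appendix
\section{A Liouville lemma}\label{sec:app}

The following fact is essentially contained in \cite{CPS}. We include a short
direct proof.

\begin{lemma}\label{lem:liouville}
A melting solution $u$ with $u\leq C\rho^2$ is independent of $t$.
\end{lemma}

\begin{proof}
The function $g(x,t):=u(x,t)-u(x,t-1)$ is nonnegative and subcaloric, and has
at most quadratic growth. So $S(s)g(t-s)$ is nondecreasing in $s\geq0$.
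Telescoping gives
\begin{equation}\label{eq:tele}
 \int_R^\infty g(y,t-s)\,ds\leq u(y,t-R).
\end{equation}
For $R\leq s\leq2R$ we have $G(\cdot,s)\leq2^{n/2}G(\cdot,2R)$. Averaging over
these $s$, we find
\[
 g(t)\leq2^{n/2}R^{-1}S(2R)u(t-R)\leq CR^{-1}(\rho^2+R).
\]
Letting $R\to\infty$ shows that $m:=\sup_Qg$ is finite.

The limit of $S(s)g(t-s)$ as $s\to\infty$ is a bounded ancient caloric
function, and hence a constant. It lies between $g$ and $m$, so it equals $m$.
Thus $\int G(y,s)(m-g(y,-s))\,dy\to0$. Fix $\Lambda>1$. Since
$G(\cdot,R)\leq\Lambda^{n/2}G(\cdot,s)$ for $R\leq s\leq\Lambda R$, we obtain
\[
 (\Lambda-1)m=\lim_{R\to\infty}\frac1R\int_R^{\Lambda R}\!\!
 \int G(y,R)\,g(y,-s)\,dy\,ds .
\]
By \eqref{eq:tele}, the right-hand side is bounded independently of $\Lambda$.
Therefore $m=0$, and the monotonicity of $u$ completes the proof.
\end{proof}

\end{document}
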